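\documentclass[11pt,reqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\usepackage{cite}
\usepackage{titlesec}
\titleformat{\section}{\large\bfseries\filcenter}{\thesection}{1em}{}
\titleformat{\subsection}{\bfseries}{\thesubsection}{1em}{}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theorem-intro}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\I}{\mathsf{I}}
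\newcommand{\J}{\mathsf{J}}
\newcommand{\U}{\mathsf{U}}
\renewcommand{\P}{\mathsf{P}}
\renewcommand{\S}{\mathsf{S}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}
{\Large\bf PROCA, FIERZ--PAULI AND GAUGE FIELDS\\[3mm]
ON GLOBALLY HYPERBOLIC SPACETIMES:\\[4mm]
A SHARP CRITERION FOR HADAMARD STATES}\\[6mm]
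Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Moretti, Murro and Volpe showed that the real Proca field has a quasifree Hadamard state on every globally hyperbolic spacetime. We extend their theorem to a necessary and sufficient criterion, which also applies when the mass vanishes and when the spin is two. A linear gauge theory with normally hyperbolic gauge fixing and a gauge operator of finite type has a Hadamard state if and only if the negative index of its fiber metric equals the number of gauge parameters. Nothing is assumed about the topology of the Cauchy surfaces or the behavior of the background at infinity. It follows that linearized gravity and linearized Yang--Mills--Higgs theory have Hadamard states around every smooth globally hyperbolic solution. Coupled Proca fields with invertible mass matrix have Hadamard states exactly when that matrix is positive. Away from its two critical masses, the Fierz--Pauli field on an Einstein spacetime has them exactly when the Higuchi bound holds. For these massive fields the states can be chosen pure.
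\end{abstract}

\tableofcontents

\section{Introduction}
A linear bosonic field on a globally hyperbolic spacetime $(\M,g)$ is quantized by first forming its CCR algebra and then choosing states on it. Renormalization requires the states to satisfy the \emph{Hadamard condition}, which prescribes the wavefront set of the two-point function \cite{KW,Rad,SV}. For a normally hyperbolic operator on a bundle with positive fiber metric, such states always exist \cite{FNW,IS,FS}. Vector and tensor fields carry an indefinite fiber metric. Their two-point functions can be positive only because of constraints, and the existence of Hadamard states is then a much harder question.

\subsection{Hadamard states for Proca fields}
The first example is the Proca operator $\delta d+m^2$ on $1$-forms, with $m^2>0$. Fewster and Pfenning \cite{FP} constructed Hadamard states for it when the Cauchy surfaces are compact. The main theorem of Moretti, Murro and Volpe \cite{MMV} removes the compactness assumption.

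Fewster \cite{F2} later found and repaired a gap in their computation of the wavefront set of the causal propagator. In \cite{F1} he gave another existence proof and showed that the definitions of \cite{FP} and \cite{MMV} are equivalent, as conjectured in \cite{MMV}. The most general existence results for Proca fields known to us are those of Fewster and Klein \cite{FK}. They treat multiplets with variable mass matrix, the charged field with arbitrary magnetic moment, and a Proca field coupled to a scalar field.

\subsection{Issues with vanishing mass and with spin two}
These proofs deform the theory into an ultrastatic one, where the mass gap provides a ground state. This strategy runs into two obstacles.

First, the mass may vanish. In a Higgs model the mass matrix of the vector field comes from the background Higgs field and degenerates where that field has zeros. In pure Yang--Mills theory there is no mass at all. A gauge symmetry appears, together with an infrared problem. Second, the background of a gauge field or of a spin-two field has to solve a nonlinear equation, so it cannot be deformed freely.

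The known results reflect these obstacles. Maxwell theory was treated on all globally hyperbolic spacetimes by Murro and Schmid \cite{MS}. For linearized Yang--Mills theory, Hollands \cite{Ho} considered the zero background. G\'erard and Wrochna \cite{GW2} allowed spatially compact backgrounds, with Cauchy surfaces that are compact and parallelizable or diffeomorphic to Euclidean space. Costeri, Murro, Schmid and Singh \cite{CMSS} recently treated flat connections on arbitrary globally hyperbolic spacetimes.

For linearized gravity, G\'erard, Murro and Wrochna \cite{GMuW} obtained gauge invariance and positivity up to smooth errors, under analyticity and bounded geometry assumptions. Actual states were constructed by G\'erard \cite{Ge} for compact Cauchy surfaces, and by G\'erard, Molodyk and Wrochna \cite{GMoW} for asymptotically flat metrics on $\RR^4$. The general case is stated as an open problem in \cite{CMSS}. For the massive spin-two field on a general Einstein spacetime we know of no earlier existence theorem.

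\subsection{Main results}
We use the framework of Hack and Schenkel \cite{HS}. A \emph{gauge system} consists of a formally selfadjoint operator $\P$ on a real bundle $\V_1$ and a first-order operator $\K:\Gamma(\V_0)\to\Gamma(\V_1)$ with $\P\K=0$. We require that $\P+\K\K^\dagger$ and $\K^\dagger\K$ be normally hyperbolic, and that the symbol of $\K$ be injective at nonzero complex covectors (Definition~\ref{def:gauge}). We write $\ind\V_1$ for the number of negative directions of the fiber metric of $\V_1$.

\begin{theorem-intro}[Theorems~\ref{thm:exist} and~\ref{thm:nec}]\label{thm:1}
Let $(\P,\K)$ be a gauge system on a globally hyperbolic spacetime. Its algebra of gauge-invariant observables has a quasifree Hadamard state if and only if
\[
\ind\V_1=\rk\V_0 .
\]
If this equality fails, no state, quasifree or not, satisfies the Hadamard wavefront set condition.
\end{theorem-intro}

In Stueckelberg form \cite{St}, the Proca field is the gauge system with $\V_1=T^*\M\oplus\RR$, fiber metric $g^\sharp\oplus m^2$, and $\K\epsilon=(d\epsilon,\epsilon)$. Both sides of the criterion equal $1$, and we recover the existence theorem of \cite{MMV}. For massive fields we prove more.

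\begin{theorem-intro}[Theorems~\ref{thm:proca} and~\ref{thm:FP}]\label{thm:2}
Let $(\M,g)$ be globally hyperbolic of dimension $n$.
\begin{itemize}
\item[(1)] A coupled Proca field \eqref{eq:proca}, with any metric connection and any invertible mass matrix $\sm(x)$, has a Hadamard state if and only if $\sm$ is positive definite.
\item[(2)] Let $n\geq3$, $\Ric=\Lambda g$ and $m^2\in\RR\setminus\{0,\frac{n-2}{n-1}\Lambda\}$. The Fierz--Pauli field has a Hadamard state if and only if $m^2>\max\{0,\frac{n-2}{n-1}\Lambda\}$.
\end{itemize}
In both cases, if there is a Hadamard state then there is a pure quasifree one.
\end{theorem-intro}

The inequality in (2) is the bound found by Higuchi \cite{Hi} on de Sitter space. Our last result concerns fields whose mass may vanish.

\begin{theorem-intro}[Theorem~\ref{thm:gauge}]\label{thm:3}
Each of the following theories has a quasifree Hadamard state when linearized around any smooth solution whose spacetime is globally hyperbolic:
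\begin{itemize}
\item[(1)] Yang--Mills and Yang--Mills--Higgs theory with compact structure group, on any principal bundle;
\item[(2)] Einstein gravity with any cosmological constant, in dimension $n\geq3$;
\item[(3)] Einstein--Yang--Mills--Higgs theory, in dimension $n\geq3$.
\end{itemize}
\end{theorem-intro}

The existence proof uses neither a deformation nor a complete gauge fixing. We first construct a two-point function that is gauge invariant and positive up to smooth errors. This step adapts the pseudodifferential method of \cite{Ju,GW1,GW2,GMuW}, using only properly supported operators.

The main new step is the removal of the errors. Without gauge symmetry one restores positivity by adding a large smooth positive kernel, an idea going back to \cite{DH} and developed by Fewster and Strohmaier \cite{FS}. Such a kernel destroys gauge invariance in general. We show that both errors are bounded by a single Hilbert seminorm that is locally weaker than every Sobolev norm. In the resulting Hilbert space, orthogonal projection onto the pure gauge data is a bounded operation, and every bounded form has a smooth kernel. The kernels may grow arbitrarily fast at infinity, which is why no infrared assumption is needed.

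\subsection{Structure of the paper}
Section~\ref{sec:setup} introduces gauge systems and their states. Section~\ref{sec:modsmooth} constructs the approximate two-point function, and Section~\ref{sec:exist} turns it into a state. The converse is proved in Section~\ref{sec:nec}. Theorems~\ref{thm:2} and~\ref{thm:3} are derived in Section~\ref{sec:appl}, and Section~\ref{sec:concl} lists some remaining questions.

\section{Mathematical setup}\label{sec:setup}

\subsection{Conventions and standard tools}
The spacetime $(\M,g)$ is connected and globally hyperbolic, of dimension $n\geq2$ and signature $(-,+,\dots,+)$. We fix a Cauchy temporal function $t$, put $\Sigma=t^{-1}(0)$, and denote the future unit normal of $\Sigma$ by $\nu$. Let $\cN^\pm$ be the set of nonzero null covectors $\xi$ such that $\pm\xi$ is positive on future-directed timelike vectors. We set
\[
\cH:=\{(x,\xi;y,-\xi')\mid (x,\xi)\sim(y,\xi'),\ \xi\in\cN^+\},
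\]
where $\sim$ means that the two points lie on one null bicharacteristic. The set $-\cH$, obtained by reversing both covectors, is disjoint from $\cH$.

Vector bundles are real and carry a nondegenerate symmetric fiber metric $\langle\cdot,\cdot\rangle$, which we extend to complex sections antilinearly in the first entry. We put $(f|f')=\int_\M\langle f,f'\rangle\,\vol_g$ and denote formal adjoints for this pairing by $\dagger$. The symbols $\Gamma$, $\Gamma_c$ and $\cE'$ stand for smooth sections, test sections and compactly supported distributional sections. Bidistributions on $\M$ are complex bilinear, and $W^T(f,f'):=W(f',f)$.

Pseudodifferential operators are classical and properly supported. For operators and forms, $\equiv$ means equality up to a smooth kernel. This relation is preserved by composition with pseudodifferential operators. By the closed graph theorem, a continuous operator from $\cE'$ to distributions has a smooth kernel if all its values are smooth.

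An operator $\D$ is \textbf{normally hyperbolic} if its principal part is $-g^{\mu\nu}\partial_\mu\partial_\nu\Id$. If also $\D=\D^\dagger$, there is a metric connection $\nabla$ such that $\D+\nabla^\mu\nabla_\mu$ has order zero. We use the following facts about such $\D$.
\begin{itemize}
\item[(F1)] The Cauchy problem is well posed, for smooth and for distributional data. There are continuous Green operators $\G^\pm$, inverse to $\D$ on sections with past (respectively future) compact support, with $\supp\G^\pm f\subset J^\pm(\supp f)$. A differential operator intertwining two such operators also intertwines their Green operators \cite{BGP,Ba}. We write $\G=\G^+-\G^-$ and $\G(f,f')=(\bar f|\G f')$, so that $\G^T=-\G$.
\item[(F2)] If $\D u=0$, then $\WF(u)$ is a union of null bicharacteristics \cite{DH,De}.
\item[(F3)] $\WF(\G)=\cH\cup(-\cH)$. Let $A,A'$ be pseudodifferential operators with principal symbols $a,a'$. Suppose that $a(x,\xi)\,\Pi\,a'(y,\xi')\neq0$ whenever $(x,\xi)\sim(y,\xi')$, where $\Pi$ is parallel transport along the corresponding geodesic. Then $\WF(A\G A')=\WF(\G)$ \cite[Theorem 1.1 and Corollary 1.2]{F2}.
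\end{itemize}
We also need a criterion from functional analysis.
\begin{itemize}
\item[(F4)] Let $T$ be a continuous linear map between separable Fr\'echet spaces. If the range of its transpose is sequentially weak-$*$ closed, then $\ran T$ is closed and equals the annihilator of the kernel of the transpose.
\end{itemize}
This combines the Krein--\v Smulian theorem and the closed range theorem \cite[IV.6.4, IV.7.7]{Sch}. Sequences suffice because equicontinuous subsets of the dual are weak-$*$ metrizable.

\subsection{Gauge systems and Hadamard states}
\begin{definition}\label{def:gauge}
A \textbf{gauge system} consists of real differential operators $\P:\Gamma(\V_1)\to\Gamma(\V_1)$ and $\K=\sk^\mu\partial_\mu+(\text{order }0):\Gamma(\V_0)\to\Gamma(\V_1)$ such that
\begin{itemize}
\item[(G1)] $\P=\P^\dagger$ and $\P\K=0$;
\item[(G2)] $\D_1:=\P+\K\K^\dagger$ and $\D_0:=\K^\dagger\K$ are normally hyperbolic;
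\item[(G3)] $\K$ is of \textbf{finite type}: $\sk(\zeta):=\sk^\mu\zeta_\mu$ is injective on the complexified fiber for every nonzero complex covector $\zeta$.
\end{itemize}
\end{definition}
Objects attached to $\D_j$ carry the index $j$. From (G1) we get $\D_1\K=\K\D_0$ and $\K^\dagger\D_1=\D_0\K^\dagger$, and the same relations hold for the Green operators.

The gauge-invariant linear observables are labelled by
\[
\cZ:=\{f\in\Gamma_c(\V_1)\mid\K^\dagger f=0\}\supset\P\Gamma_c(\V_1).
\]
The \textbf{algebra of observables} $\cA$ is the unital $*$-algebra generated by Hermitian elements $\fa(f)$, linear in $f\in\cZ$, subject to
\[
\fa(\P h)=0\quad(h\in\Gamma_c(\V_1)),\qquad[\fa(f),\fa(f')]=i\G_1(f,f')\,1 .
\]
The two-point function of a state $\omega$ is $\omega_2(f,f')=\omega(\fa(f)\fa(f'))$.

\begin{definition}\label{def:had}
A quasifree state on $\cA$ is \textbf{Hadamard} if $\omega_2$ is the restriction to $\cZ\times\cZ$ of a bidistribution $W$ on $\V_1$ such that
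\begin{itemize}
\item[(H1)] $W$ is a bisolution of $\D_1$, and $W-W^T=i\G_1$;
\item[(H2)] $W(f,\K h)=0$ for $f\in\cZ$ and $h\in\Gamma_c(\V_0)$;
\item[(H3)] $W(\bar f,f)\geq0$ for $f$ in the complexification $\cZ_\CC$;
\item[(H4)] $\WF(W)=\cH$.
\end{itemize}
\end{definition}
Conversely, every such $W$ defines a quasifree state. Indeed, since $\P=\D_1-\K\K^\dagger$, both $W$ and $\G_1$ vanish on $\cZ\times\P\Gamma_c(\V_1)$, and hence so does $W^T$. Thus $W$ descends to a positive form on $\cZ/\P\Gamma_c(\V_1)$ with the correct antisymmetric part, and Wick's rule gives a state \cite{KW,KM}.

\begin{remark}
The covariances $W(\bar f,f')$ and $W(f',\bar f)$ satisfy conditions (1)--(5) in the definition of a Hadamard state in \cite[Section 1.1]{GMoW}. Our signs are such that, for $\partial_t^2+\omega^2$, the kernel of $\G$ is $\omega^{-1}\sin\omega(t-t')$ and the ground state has kernel $(2\omega)^{-1}e^{i\omega(t-t')}$. The opposite convention is obtained by complex conjugation.
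\end{remark}

The meaning of the index condition is explained by linear algebra.

\begin{lemma}\label{lem:index}
We have $\ind\V_1\geq\rk\V_0$. Let $\xi$ be a nonzero real null covector. If equality holds, the fiber metric is positive semidefinite on $\ker\sk(\xi)^\dagger$, with null space $\ran\sk(\xi)$. Otherwise $\ker\sk(\xi)^\dagger$ contains a real vector of negative square.
\end{lemma}
\begin{proof}
By (G2), $\sk(\xi)^\dagger\sk(\xi)=g^\sharp(\xi,\xi)\Id=0$. With (G3), this shows that $L=\ran\sk(\xi)$ is totally isotropic of dimension $r=\rk\V_0$. Moreover $\ker\sk(\xi)^\dagger=L^\perp$. The fiber is the orthogonal sum of $r$ hyperbolic planes, whose sum contains $L$, and of a copy of $L^\perp/L$. Hence $L^\perp/L$ is nondegenerate of index $\ind\V_1-r$.
\end{proof}

\subsection{Operators of finite type}
The following consequences of (G3) are of a classical kind, see \cite{Sm}. The second one is needed only in Section~\ref{sec:nec}.

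\begin{lemma}\label{lem:finite}
\begin{itemize}
\item[(1)] If a smooth solution of $\K u=0$ on a connected open set vanishes near one point, then it vanishes identically.
\item[(2)] Let $\Omega$ be a sufficiently small coordinate ball around a given point, and let $\Gamma_{\overline\Omega}$ denote the Fr\'echet space of smooth sections supported in $\overline\Omega$. Then $\K^\dagger:\Gamma_{\overline\Omega}(\V_1)\to\Gamma_{\overline\Omega}(\V_0)$ has closed range.
\end{itemize}
\end{lemma}
\begin{proof}
Trivialize the bundles near a point $x$. The maximal minors of $\sk_x(\zeta)$ have no common zero except $\zeta=0$. By the Nullstellensatz, the ideal they generate contains all monomials of some degree $N\geq1$. By Cramer's rule, each minor times $\Id$ is a left polynomial multiple of $\sk_x$. Therefore the map $l\mapsto l\,\sk_y$, from homogeneous matrix polynomials of degree $N-1$ to homogeneous square matrix polynomials of degree $N$, is onto for $y=x$. For $y$ near $x$ it then has a right inverse depending smoothly on $y$. Near $x$ we obtain identities
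\begin{equation}\label{eq:finite}
\partial^\alpha u=l_\alpha\K u+l'_\alpha u\qquad(|\alpha|=N),
\end{equation}
where $l_\alpha,l'_\alpha$ are differential operators of order at most $N-1$.

(1) If $\K u=0$, then by \eqref{eq:finite} the $(N-1)$-jet of $u$ solves a homogeneous linear ordinary differential equation along every curve near $x$. So the set where $u$ vanishes to infinite order is open. It is also closed.

(2) We use Lions' lemma: for every integer $s$, a distribution on $\Omega$ whose first derivatives lie in $H^{s-1}(\Omega)$ belongs to $H^s(\Omega)$ \cite[Proposition 2.10]{AG}. Applying it $N$ times to \eqref{eq:finite}, we see that $u,\K u\in H^{s-1}(\Omega)$ imply $u\in H^s(\Omega)$. The closed graph theorem gives
\[
\|u\|_{H^s}\leq c\,(\|\K u\|_{H^{s-1}}+\|u\|_{H^{s-1}}).
\]
By Rellich's theorem, $\K H^s(\Omega)$ is therefore closed in $H^{s-1}(\Omega)$.

The dual of $\Gamma_{\overline\Omega}=\bigcap_kH^k_0(\Omega)$ is $\bigcup_kH^{-k}(\Omega)$, and the transpose of $\K^\dagger$ is $\K$. A weak-$*$ convergent sequence $\K u_j$ is equicontinuous, hence bounded in some $H^{-k}(\Omega)$. Iterating the regularity statement gives $u_j\in H^{1-k}(\Omega)$. The limit then belongs to the weakly closed subspace $\K H^{1-k}(\Omega)$, and (F4) applies.
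\end{proof}

\section{Two-point functions modulo smooth kernels}\label{sec:modsmooth}

\subsection{The gauge operator on Cauchy data}
We pass to Cauchy data as in \cite{GW2}. Let $X_j=\Gamma_c(\V_j|_\Sigma\oplus\V_j|_\Sigma)$, let $\rho u=(u,\nabla_\nu u)|_\Sigma$, and let $\U_ja$ be the solution of $\D_ju=0$ with $\rho u=a$. Forms on Cauchy data are extended sesquilinearly. Put
\[
q_j(a,b):=i\int_\Sigma\big(\langle a_1,b_0\rangle-\langle a_0,b_1\rangle\big)\vol_\Sigma .
\]
This form is Hermitian, and Green's formula reads
\begin{equation}\label{eq:green}
q_j(\rho\G_jf,b)=i(f|\U_jb),\qquad\text{so that}\qquad q_j(\rho\G_jf,\rho\G_jf')=i(f|\G_jf').
\end{equation}
By the first identity and transposition, $\rho\G_j$ extends to a continuous map $\cE'(\M)\to\cE'(\Sigma)$. Let $\chi$ be a smooth function of $t$, equal to $0$ for $t<-1$ and to $1$ for $t>1$. Then $[\D_j,\chi]\U_j$ is a right inverse of $\rho\G_j$, continuous on test sections and on $\cE'$. Consequently, \emph{a form on $X_j$ has a smooth kernel if and only if its pullback by $\rho\G_j$ has one.}

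Define $\kappa:=\rho\K\U_0$ and $\kappa^\dagger:=\rho\K^\dagger\U_1$. These are real differential operators on $\Sigma$, because second normal derivatives can be eliminated with the equations $\D_ju=0$. The intertwining relations give
\begin{equation}\label{eq:kappa}
\U_1\kappa=\K\U_0,\qquad\U_0\kappa^\dagger=\K^\dagger\U_1,\qquad\kappa^\dagger\kappa=0,\qquad q_1(a,\kappa e)=q_0(\kappa^\dagger a,e).
\end{equation}
For the last identity, write $a=\rho\G_1f$; by \eqref{eq:green} both sides equal $i(f|\K\U_0e)$. We set
\[
Y:=\kappa X_0\ \subset\ Z:=\{a\in X_1\mid\kappa^\dagger a=0\}.
\]
Then $q_1$ vanishes on $Z\times Y$, and
\begin{equation}\label{eq:ZY}
\rho\G_1\cZ\subset Z,\qquad\rho\G_1\K\Gamma_c(\V_0)\subset Y .
\end{equation}

Fix auxiliary positive fiber metrics on $\Sigma$. We write $(\cdot,\cdot)_{L^2}$ for the resulting scalar product and $*$ for its adjoints. A matrix $(A_{kl})_{k,l=0,1}$ of pseudodifferential operators on $\Sigma$ has \textbf{weight} $w$ if $A_{kl}$ has order $w+k-l$. Its principal symbol $\widehat A$ is the matrix of the symbols of these orders. Under composition, weights add and principal symbols multiply.

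Let $R_s$ be a diagonal elliptic operator with symbols $|\eta|^{s+1/2}$ and $|\eta|^{s-1/2}$ on the diagonal, and let $R_0'$ be a diagonal parametrix of $R_0$. If $A$ has weight $w$, then $R_{-w}AR_0'$ has order zero in the ordinary sense. In particular, if $\widehat A$ is injective, then $A$ has a left parametrix of weight $-w$.

For $\eta\in T^*_x\Sigma\setminus0$, let $\xi^\pm\in\cN^\pm$ be the covectors that restrict to $\eta$, so that $\xi^\pm(\nu)=\pm|\eta|$. Put $\iota^\pm v:=(v,\pm i|\eta|v)$. The ranges of $\iota^+$ and $\iota^-$ are complementary.

\begin{lemma}\label{lem:symbol}
The operators $\kappa$ and $\kappa^\dagger$ have weight $1$, and
\[
\widehat\kappa\,\iota^\pm=i\,\iota^\pm\sk(\xi^\pm),\qquad\widehat{\kappa^\dagger}\,\iota^\pm=-i\,\iota^\pm\sk(\xi^\pm)^\dagger .
\]
Hence there is an operator $B$ of weight $-1$ with $B\kappa\equiv1$.
\end{lemma}
\begin{proof}
Write $\sk(\xi^\pm)=\sk_\eta\pm|\eta|\sk_\nu$, separating tangential and normal parts. On solutions, $\nabla_\nu^2$ equals a tangential operator with symbol $-|\eta|^2$, up to terms of first order. Therefore
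\[
\widehat\kappa=\begin{pmatrix}i\sk_\eta&\sk_\nu\\-|\eta|^2\sk_\nu&i\sk_\eta\end{pmatrix},
\]
which gives the first formula. The second follows on replacing $\sk$ by $-\sk^\dagger$. By (G3), $\widehat\kappa$ is injective.
\end{proof}

\subsection{Frequency splitting}
Let $\cE_j^\pm$ be the space of Cauchy data $a\in\cE'(\Sigma)$ with $\WF(\U_ja)\subset\cN^\pm$. The intersection $\cE_j^+\cap\cE_j^-$ consists exactly of the smooth compactly supported data. The next lemma is a form, without uniformity assumptions, of the splitting used in \cite{GW1,GW2,GMuW}.

\begin{lemma}\label{lem:split}
There are operators $c_j^\pm$ of weight $0$ with $c_j^++c_j^-=1$ and $c_j^\pm\cE'\subset\cE_j^\pm$. The principal symbol of $c_j^\pm$ is the projection onto $\ran\iota^\pm$ along $\ran\iota^\mp$. Moreover,
\begin{equation}\label{eq:c}
c_j^\pm c_j^\mp\equiv0,\qquad(c_j^\pm)^2\equiv c_j^\pm,\qquad c_1^\pm\kappa\equiv\kappa c_0^\pm,\qquad c_0^\pm\kappa^\dagger\equiv\kappa^\dagger c_1^\pm .
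\end{equation}
\end{lemma}
\begin{proof}
We drop the index $j$ and recall the geometric optics construction \cite[Chapter VIII]{Ta}. In a small chart of $\Sigma$ and for small $|t|$, there are phase functions $\varphi^\pm(t,x,\eta)$ with $d\varphi^\pm\in\cN^\pm$ and $\varphi^\pm|_{t=0}=x\cdot\eta$. Since $\D$ has scalar principal part, the transport equations are linear ordinary differential equations. They yield classical matrix amplitudes $\alpha^\pm$ of order zero, equal to $\Id$ at $t=0$, with the following property. For $v\in\cE'$ supported in the chart, the distribution
\[
u^\pm=(2\pi)^{1-n}\int e^{i\varphi^\pm}\alpha^\pm\,\widehat v(\eta)\,d\eta
\]
has $\D u^\pm$ smooth and $\WF(u^\pm)\subset\cN^\pm$. After a cutoff away from its singular support, $u^\pm$ is defined on a slab around $\Sigma$. Up to smooth terms its Cauchy data are $(v,b^\pm v)$, where $b^\pm$ is pseudodifferential with principal symbol $\pm i|\eta|$. By (F1), $\U(v,b^\pm v)-u^\pm$ is smooth near $\Sigma$. By (F2), $(v,b^\pm v)\in\cE^\pm$.

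This property is linear in $v$. A locally finite partition of unity therefore gives properly supported operators $b^\pm$ on $\Sigma$, with the same principal symbols, such that $(v,b^\pm v)\in\cE^\pm$ for all $v\in\cE'$. Let $b'$ be a parametrix of $b^+-b^-$, and define
\[
c^+a:=(v,b^+v)\quad\text{with}\quad v=b'(a_1-b^-a_0),\qquad c^-:=1-c^+ .
\]
Then $c^-a$ differs from $(a_0-v,b^-(a_0-v))$ by smooth data, so $c^\pm a\in\cE^\pm$. The weights and principal symbols can be read off from the formula.

The operator $c^+c^-=c^-c^+$ takes values in $\cE^+\cap\cE^-$, so it is smoothing. By \eqref{eq:kappa}, $\kappa\cE_0^\pm\subset\cE_1^\pm$. Hence $c_1^+\kappa-\kappa c_0^+=\kappa c_0^--c_1^-\kappa$ takes values in $\cE_1^+\cap\cE_1^-$ and is smoothing too. The same argument applies to $\kappa^\dagger$.
\end{proof}

For real $a,b\in X_1$ put $\mu(a,b):=\frac12\mathrm{Re}\,\big(q_1(a,c_1^+b)+q_1(b,c_1^+a)\big)$. We consider the Hermitian form
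\[
\lambda:=\mu+\tfrac12q_1 .
\]
For any form $\gamma$ on $X_1$ we write $W_\gamma(f,f'):=\gamma(\rho\G_1\bar f,\rho\G_1f')$.

\begin{proposition}\label{prop:WF}
The bidistribution $W_\lambda$ satisfies {\rm(H1)} and {\rm(H4)}, and
\begin{equation}\label{eq:lambda}
\lambda\equiv q_1(\cdot\,,c_1^+\cdot)\equiv q_1(c_1^+\cdot\,,c_1^+\cdot).
\end{equation}
\end{proposition}
\begin{proof}
We drop the index $1$. Property (H1) follows from \eqref{eq:green}, because $\mu$ is real and symmetric.

Choose pseudodifferential operators $Q^\pm$ on $\M$ with $Q^++Q^-=1$, such that $Q^\pm$ is microlocally smoothing near $\cN^\mp$. For $f\in\cE'(\M)$ and $a=\rho\G f$, the section
\[
\U c^+a-Q^+\G f=Q^-\U c^+a-Q^+\U c^-a
\]
is smooth. Thus $\U c^\pm\rho\G\equiv Q^\pm\G$. Let $\gamma=q(\cdot\,,c^+\cdot)$. By \eqref{eq:green}, $W_\gamma$ is the kernel of $i\U c^+\rho\G$. By (F3), $W=W_\gamma$ therefore satisfies
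\begin{equation}\label{eq:char}
\WF(W)\subset\cH,\qquad\WF(W-i\G)\subset-\cH .
\end{equation}
Together with (F3), these inclusions force $\WF(W)=\cH$. They also determine $W$ up to a smooth kernel, since $\cH\cap(-\cH)=\emptyset$.

Transposition and complex conjugation each exchange $\cH$ with $-\cH$ and send $i\G$ to $-i\G$. Hence \eqref{eq:char} holds for each of
\[
W_\gamma,\qquad W_\gamma^T+i\G,\qquad\overline{W_\gamma}+i\G,\qquad\overline{W_\gamma}^{\,T},
\]
and so for their average, which is $W_\lambda$. This proves (H4) and $\lambda\equiv\gamma$. Since $\lambda$ is Hermitian, we get $q(c^+\cdot\,,\cdot)\equiv q(\cdot\,,c^+\cdot)$. The rest of \eqref{eq:lambda} follows from $(c^+)^2\equiv c^+$.
\end{proof}

\subsection{Gauge invariance and positivity up to smooth errors}
\begin{proposition}\label{prop:errors}
Assume that $\ind\V_1=\rk\V_0$. There are forms $s_1$ on $X_1\times X_0$ and $s_2$ on $X_1\times X_1$, both with smooth kernels, such that
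\[
\lambda(a,\kappa e)=s_1(a,e),\qquad\lambda(a,a)\geq-|s_2(a,a)|\qquad\text{for all }a\in Z_\CC,\ e\in X_0 .
\]
\end{proposition}
\begin{proof}
By \eqref{eq:lambda}, \eqref{eq:c} and \eqref{eq:kappa},
\[
\lambda(\cdot\,,\kappa\,\cdot)\equiv q_1(\cdot\,,\kappa c_0^+\cdot)=q_0(\kappa^\dagger\cdot\,,c_0^+\cdot).
\]
The last form vanishes when its first argument is in $Z_\CC$. This gives $s_1$.

For the lower bound we introduce
\[
L_1:=c_1^-,\qquad L_2:=c_0^+B,\qquad L_3:=\kappa^\dagger,
\]
of weights $w_1=0$, $w_2=-1$, $w_3=1$.

\emph{Step 1: the symbol.} We claim that the integrand of $q_1(a,a)$ is strictly positive at every nonzero fiber vector $a$ annihilated by $\widehat L_1,\widehat L_2,\widehat L_3$ at a point $(x,\eta)$. The first and third conditions say that $a=\iota^+v$ with $\sk(\xi^+)^\dagger v=0$. The integrand equals $2|\eta|\langle v,v\rangle$, which is nonnegative by Lemma~\ref{lem:index}. If it is zero, the same lemma gives $v=i\sk(\xi^+)v'$ for some $v'$, that is, $a=\widehat\kappa\,\iota^+v'$. Then $0=\widehat L_2a=\iota^+v'$, so $a=0$.

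\emph{Step 2: an approximate square root.} For a smooth positive function $\theta$ on $\Sigma$, consider the Hermitian form
\[
q_\theta(a,a):=q_1(a,a)+\sum_{k=1}^3\|\theta R_{-w_k}L_ka\|_{L^2}^2 .
\]
We have $q_\theta(R_0'b,R_0'b)=(b,Hb)_{L^2}$, where $H=H^*$ has ordinary order zero. Over a compact subset of $\Sigma$, the pairs of a unit covector and a unit fiber vector at which $q_1$ contributes a nonpositive amount to the symbol of $H$ form a compact set. By Step 1, the other terms are bounded below on that set by a positive multiple of $\theta^2$. We can therefore choose $\theta$, growing fast enough at infinity, so that the principal symbol of $H$ is positive definite everywhere.

It follows that $H\equiv A^*A$ for some $A$ of order zero. Indeed, start with the positive square root $\alpha$ of the principal symbol. A selfadjoint error with leading symbol $\varepsilon$ is lowered by one order on adding to $A$ an operator with symbol $\frac12\alpha^{-1}\varepsilon$, and we conclude by asymptotic summation. Since $R_0'R_0\equiv1$,
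\begin{equation}\label{eq:square}
q_\theta\equiv(AR_0\,\cdot\,,AR_0\,\cdot)_{L^2}.
\end{equation}

\emph{Step 3: restriction to $Z$.} Let $T:=(1-\kappa c_0^+B)c_1^+$. From \eqref{eq:c}, $B\kappa\equiv1$ and $\kappa^\dagger\kappa=0$ we obtain
\[
L_1T\equiv0,\qquad L_2T\equiv0,\qquad L_3T=\kappa^\dagger c_1^+\equiv c_0^+\kappa^\dagger .
\]
So each $L_kT$ agrees on $Z_\CC$ with a properly supported smoothing operator. By \eqref{eq:kappa},
\[
q_\theta(Ta,Ta)=q_1(c_1^+a,c_1^+a)-2\,\mathrm{Re}\,q_0(L_3Ta,c_0^+Bc_1^+a)+\sum_{k=1}^3\|\theta R_{-w_k}L_kTa\|_{L^2}^2 .
\]
On $Z_\CC$, every term on the right except the first is the restriction of a form with smooth kernel. By \eqref{eq:lambda} and \eqref{eq:square}, there is thus a form $s_2$ with smooth kernel such that
\[
\lambda(a,a)=\|AR_0Ta\|_{L^2}^2+s_2(a,a)\qquad(a\in Z_\CC).\qedhere
\]
\end{proof}

\section{Existence of Hadamard states}\label{sec:exist}

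\subsection{A solvability result on the Cauchy surface}
The error $s_1(a,e)$ is smooth as a function of the gauge parameter $e$. We need it to be smooth as a function of the pure gauge datum $\kappa e$. This will follow from the next lemma, whose proof is Malgrange's argument for elliptic equations \cite{Ma}.

\begin{lemma}\label{lem:solve}
The space $N:=\{e\in\cE'(\Sigma)\mid\kappa e=0\}$ is finite dimensional and consists of smooth data. The range of $\kappa^*$, acting on smooth data with arbitrary support, is the space of all smooth data that are $L^2$-orthogonal to $N$.
\end{lemma}
\begin{proof}
Since $B\kappa\equiv1$, a distribution $e$ is smooth wherever $\kappa e$ is smooth.

We first prove unique continuation. Let $\kappa e=0$ on a connected open set $O\subset\Sigma$, and let $e$ vanish on a nonempty open subset of $O$. The domain of dependence of $O$ is open, connected and globally hyperbolic. Let $u$ solve $\D_0u=0$ there, with data $e$. Then $\K u$ solves $\D_1\K u=0$ with zero data, so $\K u=0$. As $u$ vanishes on an open set, Lemma~\ref{lem:finite}(1) gives $u=0$. Hence $e=0$ on $O$.

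In particular, $N=0$ if $\Sigma$ is not compact. Also, for every compact $C\subset\Sigma$ there is a compact $C'\subset\Sigma$ such that
\begin{equation}\label{eq:convex}
e\in\cE',\quad\supp\kappa e\subset C\quad\Longrightarrow\quad\supp e\subset C' .
\end{equation}
To see this, enlarge $C$ to a compact domain with smooth boundary, so that $\Sigma\setminus C$ has finitely many components. By unique continuation, $e$ vanishes on each component that is not relatively compact. Take for $C'$ the union of $C$ and the other components.

Let $\|\cdot\|_s$ be a norm of $H^s\oplus H^{s-1}$ on data supported in $C'$. For such data, $B\kappa\equiv1$ shows that $\|e\|_{s+1}$ is finite whenever $\|\kappa e\|_s$ is, and that
\[
\|e\|_{s+1}\leq c\,(\|\kappa e\|_s+\|e\|_s).
\]
By Rellich's theorem, $N$ is finite dimensional also for compact $\Sigma$. For the same reason the term $\|e\|_s$ can be dropped, with a larger constant, when $e\perp N$.

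Now suppose that $\kappa e_j$ converges weakly in $\cE'$, where $e_j\in\cE'$. We may assume $e_j\perp N$. By the Banach--Steinhaus theorem, the $\kappa e_j$ are supported in one compact set and bounded in one Sobolev norm. By \eqref{eq:convex} and the estimate, the same holds for the $e_j$. A subsequence converges weakly to some $e\in\cE'$, and $\lim\kappa e_j=\kappa e$. The claim follows from (F4).
\end{proof}

\subsection{A Hilbert seminorm controlling both errors}
\begin{proposition}\label{prop:p}
Assume that $\ind\V_1=\rk\V_0$. There is a real positive semidefinite scalar product on $X_1$ whose seminorm $p$, extended to the complexification, has the following properties.
\begin{itemize}
\item[(1)] Every form $s$ on $X_1$ with $|s(a,b)|\leq c\,p(a)p(b)$ has a smooth kernel.
\item[(2)] $|\lambda(a,y)|\leq p(a)p(y)$ for $a\in Z$ and $y\in Y$.
\item[(3)] $\lambda(a,a)\geq-p(a)^2$ for $a\in Z_\CC$.
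\end{itemize}
\end{proposition}
\begin{proof}
The space of smooth kernels is the completed projective tensor product of two Fr\'echet spaces of smooth sections. By Grothendieck's description of its elements \cite[Theorems 45.1 and 51.6]{Tr}, the forms of Proposition~\ref{prop:errors} can be written as
\[
s_1(a,e)=\sum_j\alpha_j\,(a,u_j)_{L^2}(v_j,e)_{L^2},\qquad
s_2(a,b)=\sum_j\alpha'_j\,(a,u'_j)_{L^2}(v'_j,b)_{L^2}.
\]
Here $\alpha,\alpha'\in\ell^1$, and $u_j,v_j,u_j',v_j'$ tend to zero in the $C^\infty$ topology. Splitting into real and imaginary parts, we may take these four sequences to be real.

Let $\pi_N$ be the $L^2$-orthogonal projection onto $N$. It is real and of finite rank, and it is continuous on smooth data. By Lemma~\ref{lem:solve}, $(1-\pi_N)v_j$ is a null sequence in the closed range of $\kappa^*$. By the open mapping theorem, there is a null sequence of real smooth data $w_j$ with $\kappa^*w_j=(1-\pi_N)v_j$. Since $\kappa e=\kappa(1-\pi_N)e$, for $a\in Z$ we get
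\[
\lambda(a,\kappa e)=s_1\big(a,(1-\pi_N)e\big)=\sum_j\alpha_j\,(a,u_j)_{L^2}(w_j,\kappa e)_{L^2}.
\]
Define
\[
p(a)^2:=\sum_j|\alpha_j|\big(|(u_j,a)_{L^2}|^2+|(w_j,a)_{L^2}|^2\big)+\sum_j|\alpha'_j|\big(|(u'_j,a)_{L^2}|^2+|(v'_j,a)_{L^2}|^2\big).
\]
Properties (2) and (3) follow from the Cauchy--Schwarz inequality.

All the sequences are bounded in $C^\infty$. Hence, for every compact $C$ and every $k$, we have $p(a)\leq c_{C,k}\|a\|_{H^{-k}}$ for $a$ supported in $C$. Let $s$ be as in (1) and evaluate it on localized plane waves of frequencies $\eta,\eta'$. The result is $O((1+|\eta|)^{-k}(1+|\eta'|)^{-k})$ for every $k$, so the kernel of $s$ is smooth.
\end{proof}

\subsection{The smooth correction}
\begin{proposition}\label{prop:correct}
Assume that $\ind\V_1=\rk\V_0$. There is a real symmetric form $s$ on $X_1$, with smooth kernel, such that $\lambda+s$ vanishes on $Z\times Y$ and is positive semidefinite on $Z_\CC$.
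\end{proposition}
\begin{proof}
Let $\cK$ be the real Hilbert space obtained by completing $X_1/\ker p$. We use the same letter for a datum and for its class in $\cK$. Let $\pi_Y$ and $\pi_Z$ be the orthogonal projections onto the closures $\overline Y\subset\overline Z$ of the images of $Y$ and $Z$.

On $Z\times Y$ the form $q_1$ vanishes, so there $\lambda$ coincides with the real symmetric form $\mu$. By Proposition~\ref{prop:p}(2), it induces a real bilinear form $\beta$ on $\overline Z\times\overline Y$ of norm at most $1$, symmetric on $\overline Y\times\overline Y$. Put
\[
s_0(a,b):=\beta(\pi_Za,\pi_Yb)+\beta(\pi_Zb,\pi_Ya)-\beta(\pi_Ya,\pi_Yb).
\]
This form is real and symmetric, of norm at most $3$. For $a\in Z$ and $b\in Y$ the last two terms cancel, and $s_0(a,b)=\lambda(a,b)$. Hence the Hermitian form $\lambda':=\lambda-s_0$ vanishes on $Z\times Y$ and on $Y\times Z$.

Let $a\in Z_\CC$. For every $y\in Y_\CC$, Proposition~\ref{prop:p}(3) gives
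\[
\lambda'(a,a)=\lambda'(a+y,a+y)\geq-4\,p(a+y)^2 .
\]
Taking the supremum over $y$, we find $\lambda'(a,a)\geq-4\|(1-\pi_Y)a\|_\cK^2$. We therefore set
\[
s(a,b):=-s_0(a,b)+4\big((1-\pi_Y)a,(1-\pi_Y)b\big)_\cK .
\]
Then $\lambda+s$ is positive semidefinite on $Z_\CC$. It vanishes on $Z\times Y$, because the second term of $s$ is zero for $b\in Y$. Finally, $s$ is bounded on $\cK$, so its kernel is smooth by Proposition~\ref{prop:p}(1).
\end{proof}

The passage from $p(a)^2$ to $\inf_yp(a+y)^2$ is the classical \emph{shorting} of a positive form \cite{AT}. Here it makes the positive correction gauge invariant while keeping it smooth. We can now prove the first half of Theorem~\ref{thm:1}.

\begin{theorem}\label{thm:exist}
If a gauge system satisfies $\ind\V_1=\rk\V_0$, then $\cA$ has a quasifree Hadamard state.
\end{theorem}
\begin{proof}
Take $W:=W_\lambda+W_s$, with $s$ as in Proposition~\ref{prop:correct}. The term $W_s$ is a smooth symmetric bisolution of $\D_1$, so (H1) and (H4) follow from Proposition~\ref{prop:WF}. Properties (H2) and (H3) follow from \eqref{eq:ZY} and Proposition~\ref{prop:correct}.
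\end{proof}

\section{Necessity of the index condition}\label{sec:nec}
For $\V_0=0$, the next theorem is the known obstruction for indefinite fiber metrics \cite{SV,GW2}. In general we have to find high-frequency test sections of negative norm that satisfy the constraint $\K^\dagger f=0$ exactly.

\begin{theorem}\label{thm:nec}
Suppose that $\cA$ has a state whose two-point function is the restriction of a bidistribution $W$ with $\WF(W)\subset\cH$. Then $\ind\V_1=\rk\V_0$.
\end{theorem}
\begin{proof}
Suppose not. We write $\D,\G$ for $\D_1,\G_1$.

\emph{Step 1: a negative polarization.} Near some point choose a real function $\varphi$ with $d\varphi\in\cN^+$. The vector field $L=-\mathrm{grad}\,\varphi$ is null and future directed. The map $\sk(d\varphi)^\dagger$ is onto, so its kernel is a subbundle. By Lemma~\ref{lem:index}, this subbundle has a real local section $v$ with $\langle v,v\rangle<0$.

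Choose a causally convex open neighborhood $O$ of the point, so small that $\langle v(x),\Pi v(y)\rangle<0$ whenever $x,y$ lie on one integral curve of $L$ in $O$. Here $\Pi$ is parallel transport along that curve. The set $O$ is globally hyperbolic, and its Green operators are restrictions of those of $\M$. Let $\Omega$ be a ball as in Lemma~\ref{lem:finite}(2), with $\overline\Omega\subset O$. Put $a_0=\chi v$, where $\chi\geq0$ is a nonzero test function on $\Omega$.

\emph{Step 2: the commutator at high frequency.} With $\cT:=2\nabla_L+\dv L$ we have
\[
\D(e^{i\tau\varphi}b)=e^{i\tau\varphi}(i\tau\cT b+\D b).
\]
The maximal integral curves of $L$ meet every Cauchy surface of $O$. Integration along them gives an inverse $\cT_\pm^{-1}$ of $\cT$ on the smooth sections over $O$ supported in $J^\pm(\overline\Omega)$. For such a section $a$,
\[
\G^\pm(e^{i\tau\varphi}a)=(i\tau)^{-1}\Big(e^{i\tau\varphi}\cT_\pm^{-1}a-\G^\pm\big(e^{i\tau\varphi}\D\cT_\pm^{-1}a\big)\Big).
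\]
By continuity of $\G^\pm$, the left side is $O(\tau^{k_0})$ on $\overline\Omega$ as $\tau\to+\infty$, with $k_0$ independent of $a$. Iterating the identity $k_0+2$ times gives
\begin{equation}\label{eq:wkb}
i\G^\pm(e^{i\tau\varphi}a)=\tau^{-1}e^{i\tau\varphi}\cT_\pm^{-1}a+O(\tau^{-2})\qquad\text{uniformly on }\overline\Omega .
\end{equation}
If $\gamma$ is the integral curve of $L$ with $\gamma(0)=x$, then
\[
(\cT_+^{-1}-\cT_-^{-1})a_0(x)=\frac12\int\exp\Big(\frac12\int_0^s(\dv L)(\gamma(s'))\,ds'\Big)\,\Pi a_0(\gamma(s))\,ds .
\]
By Step 1, the number $c:=(a_0|(\cT_+^{-1}-\cT_-^{-1})a_0)$ is strictly negative.

\emph{Step 3: solving the constraint.} Choose $k$ such that $W$ and $\G$ are bounded by a multiple of $\|f\|_{C^k}\|f'\|_{C^k}$ on sections supported in $\overline\Omega$. By Lemma~\ref{lem:finite}(2) and the open mapping theorem, there are $k'$ and $C$ with the following property: every $w\in\K^\dagger\Gamma_{\overline\Omega}(\V_1)$ equals $\K^\dagger h$ for some $h\in\Gamma_{\overline\Omega}(\V_1)$ with $\|h\|_{C^k}\leq C\|w\|_{C^{k'}}$.

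Let $\ell=k+k'+2$. Using a smooth right inverse of $\sk(d\varphi)^\dagger$, choose test sections $a_1,\dots,a_\ell$ on $\Omega$ with $i\sk(d\varphi)^\dagger a_{j+1}=\K^\dagger a_j$. Then
\[
f_\tau:=e^{i\tau\varphi}\sum_{j=0}^\ell\tau^{-j}a_j\qquad\text{satisfies}\qquad\K^\dagger f_\tau=\tau^{-\ell}e^{i\tau\varphi}\K^\dagger a_\ell .
\]
So there is $h_\tau$, supported in $\overline\Omega$ and with $\|h_\tau\|_{C^k}=O(\tau^{-k-2})$, such that $z_\tau:=f_\tau-h_\tau\in\cZ_\CC$.

\emph{Step 4: the contradiction.} We have $\|f_\tau\|_{C^k}=O(\tau^k)$. Positivity and the commutation relations therefore give
\[
0\leq W(\bar z_\tau,z_\tau)=W(z_\tau,\bar z_\tau)+i(z_\tau|\G z_\tau)=W(f_\tau,\bar f_\tau)+i(f_\tau|\G f_\tau)+O(\tau^{-2}).
\]
No point $(x,-d\varphi(x);y,d\varphi(y))$ lies in $\cH$, so $W(f_\tau,\bar f_\tau)$ decreases rapidly. By \eqref{eq:wkb}, the right side is $c\,\tau^{-1}+O(\tau^{-2})$, which is negative for large $\tau$.
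\end{proof}

\section{Proca, Yang--Mills and spin-two fields}\label{sec:appl}

\subsection{Massive fields and pure states}
We call a gauge system \textbf{massive} if there is an orthogonal splitting $\V_1=\V\oplus\V'$, with $\rk\V'=\rk\V_0<\rk\V$, such that the $\V'$-component $\K'$ of $\K$ has an inverse that is a differential operator. Let $\I:\V\to\V_1$ be the inclusion. The field operator in unitary gauge is
\[
\P_u:=\I^\dagger\P\I .
\]
We shall see that it has Green operators $\G_u^\pm$. Its CCR algebra $\cA_u$ is defined like $\cA$, with $\P_u$ and $\G_u$ in place of $\P$ and $\G_1$, and with generators labelled by all of $\Gamma_c(\V)$. As in \cite{MMV}, the Hadamard condition on $\cA_u$ is $\WF(\omega_2)=\cH$. We call a quasifree state \textbf{pure} if the corresponding state of the Weyl algebra is pure.

\begin{proposition}\label{prop:massive}
For a massive gauge system, $\P_u$ is Green hyperbolic and $\cA_u\cong\cA$. The algebra $\cA_u$ has a Hadamard state if and only if $\ind\V_1=\rk\V_0$. In that case it has a pure quasifree Hadamard state.
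\end{proposition}
\begin{proof}
\emph{The algebras.} Let $\J=\K'^{-1}\mathrm{pr}_{\V'}$, so that $\J\K=1$ and $\J\I=0$. The operator $1-\K\J$ has no $\V'$-component, so $1-\K\J=\I\S$ for a differential operator $\S$. It satisfies
\[
\S\K=0,\qquad\S\I=1,\qquad\P=\S^\dagger\P_u\S .
\]
Put $\G_u^\pm:=\S\G_1^\pm\S^\dagger$. The intertwining relations give $\K^\dagger\G_1^\pm\S^\dagger=0$ and $\S\G_1^\pm\K=0$. Hence, on test sections,
\[
\P_u\G_u^\pm=\I^\dagger\P\G_1^\pm\S^\dagger=\I^\dagger\S^\dagger=1,\qquad\G_u^\pm\P_u=\S\G_1^\pm\P\I=\S\I=1 .
\]
The supports are as required, so $\G_u^\pm$ are Green operators of $\P_u$. The map $\S^\dagger:\Gamma_c(\V)\to\cZ$ is bijective, with inverse $\I^\dagger|_\cZ$. It carries $\P_u\Gamma_c(\V)$ onto $\P\Gamma_c(\V_1)$, and it pulls $\G_1$ back to $\G_u$. Thus $\cA_u\cong\cA$.

\emph{Hadamard states.} If $\omega$ is Hadamard on $\cA_u$, then Theorem~\ref{thm:nec} applies to $W=\omega_2(\I^\dagger\cdot\,,\I^\dagger\cdot)$. Conversely, under the index condition, Theorem~\ref{thm:exist} gives a quasifree state with $\omega_2=W(\S^\dagger\cdot\,,\S^\dagger\cdot)$, so that $\WF(\omega_2)\subset\cH$. Since $\omega_2-\omega_2^T=i\G_u$, equality will follow from $\WF(\G_u)=\cH\cup(-\cH)$.

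Let $B'$ be a left parametrix of $\K$ on $\M$, and put $A=1-\K B'$. Then $A\K\equiv0$, so $A\I\S\equiv A$ and
\[
(A\I)\,\G_u\,(A\I)^\dagger\equiv A\G_1A^\dagger .
\]
The principal symbols $a,a'$ of $A,A^\dagger$ have rank $\rk\V_1-\rk\V_0$. Hence $a\,\Pi\,a'$ has rank at least $\rk\V_1-2\rk\V_0>0$ for every invertible $\Pi$. By (F3),
\[
\cH\cup(-\cH)=\WF(A\G_1A^\dagger)\subset\WF(\G_u)\subset\WF(\G_1)=\cH\cup(-\cH).
\]

\emph{Purity.} We use the standard purification of a quasifree state, see \cite{Ve}. Write $\omega_2=\mu_u+\frac i2\G_u$, and form the real Hilbert space of $\mu_u$. On it, $\frac12\G_u=\mu_u(\cdot\,,T\cdot)$ for a skew-adjoint contraction $T$. Set $\mu_u':=\mu_u(\cdot\,,|T|\cdot)$ and $\omega_2':=\mu_u'+\frac i2\G_u$. As $|T|+iT\geq0$, this is the two-point function of a quasifree state on $\cA_u$. The polar factor $j$ of $T$ induces an orthogonal complex structure on the Hilbert space of $\mu_u'$, with $\frac12\G_u=\mu_u'(\cdot\,,j\,\cdot)$. So the state is pure \cite{KW,Ve}.

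It remains to show that the real symmetric form $r:=\omega_2-\omega_2'$ is smooth. Since $0\leq1-|T|\leq1\pm iT$,
\[
0\leq r(\bar f,f)\leq\min\{\omega_2(\bar f,f),\,\omega_2(f,\bar f)\}.
\]
In particular $r$ is a bidistribution. The points $(x,\xi;x,-\xi)$ and $(x,-\xi;x,\xi)$ are never both in $\cH$. By compactness of the set of directions, $r(\bar f_\xi,f_\xi)$ therefore decreases rapidly in $\xi$ for $f_\xi=e^{i\xi\cdot x}f$, whenever $f$ is supported close enough to a given point. By the Cauchy--Schwarz inequality for $r$, the localized Fourier transforms of $r$ near any pair of points decrease rapidly. Hence $r$ is smooth.
\end{proof}

\subsection{Coupled Proca fields}
Let $\E\neq0$ and $\F$ be real bundles with positive fiber metrics and arbitrary metric connections $\nabla$. The case $\F=0$ is allowed. A \textbf{coupled Proca operator} is the formally selfadjoint operator on $\V=(T^*\M\otimes\E)\oplus\F$ whose quadratic form is
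\begin{equation}\label{eq:proca}
\begin{aligned}
\mathcal Q(A,\psi)=\int_\M\Big(&\langle d_\nabla A,d_\nabla A\rangle+\langle A_\mu,(g^{\mu\nu}\sm+\Theta^{\mu\nu})A_\nu\rangle\\
&+\langle\nabla\psi,\nabla\psi\rangle+2\langle\psi,v^\mu A_\mu\rangle+\langle\psi,w\psi\rangle\Big)\vol_g .
\end{aligned}
\end{equation}
All coefficients are smooth. The mass matrix $\sm$ is a symmetric invertible endomorphism of $\E$, and the $\Theta^{\mu\nu}=-\Theta^{\nu\mu}$ are skew endomorphisms of $\E$. The $v^\mu$ map $\E$ to $\F$, and $w$ is a symmetric endomorphism of $\F$.

The operator of \cite{MMV} is the case $\E=\M\times\RR$, $\F=0$, $\sm=m^2$. The coefficients $\sm$, $\Theta$ and $v$ are the three kinds of coupling studied in \cite{FK}, where the existence of Hadamard states was shown for each of the three models.

\begin{theorem}\label{thm:proca}
A coupled Proca operator is Green hyperbolic. It has a Hadamard state if and only if $\sm$ is positive definite, and then it has a pure quasifree one.
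\end{theorem}
\begin{proof}
Take $\V_0=\E$ and $\V_1=\V\oplus\E$, with the fiber metric $\langle\cdot,\sm\,\cdot\rangle$ on the last summand. Let $\K\epsilon=(\nabla\epsilon,0,\epsilon)$, and let $\P$ be the formally selfadjoint operator with quadratic form $(A,\psi,\phi)\mapsto\mathcal Q(A-\nabla\phi,\psi)$. Conditions (G1) and (G3) hold. The operator $\K^\dagger\K=\nabla^\dagger\nabla+\sm$ is normally hyperbolic.

Since $d_\nabla\nabla\phi$ is a curvature term of order zero, the quadratic form of $\P$ contains only first derivatives. Its terms of degree two in the derivatives are
\[
\langle d_\nabla A,d_\nabla A\rangle+\langle\nabla\psi,\nabla\psi\rangle+\langle\nabla_\mu\phi,(g^{\mu\nu}\sm+\Theta^{\mu\nu})\nabla_\nu\phi\rangle .
\]
As $\Theta^{\mu\nu}\xi_\mu\xi_\nu=0$, the principal part of $\P$ is that of $\delta d$ on each of the three summands. The operator $\K\K^\dagger$ adds that of $d\delta$ on the first summand. So (G2) holds.

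The system is massive, and $\P_u$ is the given operator. Finally, $\ind\V_1=\rk\E+\ind\sm$, where $\ind\sm$ is the number of negative eigenvalues of $\sm$. Proposition~\ref{prop:massive} concludes the proof.
\end{proof}

\subsection{Yang--Mills--Higgs theory and linearized gravity}
Consider a principal bundle over $\M$ with compact structure group, and fix an invariant positive scalar product on the Lie algebra. Let $\E$ be the adjoint bundle, let $\F$ be the bundle associated with an orthogonal representation (possibly zero), and let $U$ be a smooth invariant potential. The Yang--Mills--Higgs Lagrangian of a connection with curvature $F$ and of a section $\Phi$ of $\F$ is
\[
\mathcal L=-\tfrac12\langle F,F\rangle-\tfrac12\langle\nabla\Phi,\nabla\Phi\rangle-U(\Phi).
\]
The Einstein--Yang--Mills--Higgs Lagrangian is $2\,\mathrm{Scal}_g+\mathcal L$, in suitable units. In both cases the linearized operator $\P$ at a solution is minus the Hessian of the action, and $\K$ is the infinitesimal action of the gauge transformations on that solution.

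For $n\geq3$ we give the bundle $S^2T^*\M$ the fiber metric
\begin{equation}\label{eq:dewitt}
\langle h,h\rangle=h_{\mu\nu}h^{\mu\nu}-\tfrac12(\tr h)^2 .
\end{equation}
\emph{Its index is $n$.} Indeed, $h_{\mu\nu}h^{\mu\nu}$ has index $n-1$ and is positive on $g$, so it has index $n-1$ on traceless tensors. The metric \eqref{eq:dewitt} agrees with it there, and is negative on the orthogonal line $\RR g$.

For a $1$-form $X$ put $(\sd X)_{\mu\nu}=2^{-1/2}(\nabla_\mu X_\nu+\nabla_\nu X_\mu)$. Let $\Delta_L$ be the Lichnerowicz operator, which is $\delta d+d\delta$ on functions and $1$-forms. If $\Ric=\Lambda g$, then $\Delta_L$ commutes with $d$, with $\sd$, with the trace and with multiplication by $g$ \cite{Li}. In particular it is formally selfadjoint for \eqref{eq:dewitt}. An integration by parts gives
\[
(\sd X|\sd X)=\int_\M\big(\nabla_\mu X_\nu\nabla^\mu X^\nu-\Lambda X_\mu X^\mu\big)\vol_g,\qquad\text{that is,}\qquad\sd^\dagger\sd=\Delta_L-2\Lambda .
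\]
The linearization of $2(\Ric-\Lambda g)$ is
\[
\P_E:=\Delta_L-2\Lambda-\sd\sd^\dagger .
\]

\begin{theorem}\label{thm:gauge}
The linearized theories listed in Theorem~\ref{thm:3} are gauge systems with $\ind\V_1=\rk\V_0$. Hence they have quasifree Hadamard states.
\end{theorem}
\begin{proof}
(1) Here $\V_0=\E$, $\V_1=(T^*\M\otimes\E)\oplus\F$ and $\K\epsilon=(\nabla\epsilon,-\epsilon\cdot\Phi)$. The Hessian of an invariant action at a critical point is symmetric and annihilates infinitesimal gauge transformations, which is (G1). The principal part of $\P$ is that of $\delta d\oplus\delta d$, and $\sk(\zeta)\epsilon=(\zeta\otimes\epsilon,0)$. This gives (G2) and (G3). Also $\ind\V_1=\rk\E$.

(2) Here $\V_0=T^*\M$, $\V_1=S^2T^*\M$, $\K=\sd$ and $\P=\P_E$. Both $\D_0$ and $\D_1$ equal $\Delta_L-2\Lambda$, and $\P\K=\D_1\K-\K\D_0=0$. The symmetric product of two nonzero complex covectors is nonzero, which is (G3). Finally $\ind\V_1=n=\rk\V_0$.

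(3) The bundles are the direct sums of those in (2) and (1), and
\[
\K(X,\epsilon)=\big(\sd X,\ \nabla\epsilon+2^{-1/2}F(X^\sharp,\cdot),\ 2^{-1/2}\nabla_{X^\sharp}\Phi-\epsilon\cdot\Phi\big).
\]
Condition (G1) holds as in (1). Since $\mathcal L$ contains no derivative of the metric, the terms of its Hessian that involve the metric perturbation contain at most one derivative. The principal symbols of $\P$ and $\K$ are therefore the direct sums of those in (2) and (1). Conditions (G2) and (G3) depend only on these symbols, and both index and rank are additive.

In each case Theorem~\ref{thm:exist} applies.
\end{proof}

\begin{remark}
In case (1) the vector field has the mass matrix $\epsilon\mapsto|\epsilon\cdot\Phi|^2$. It may vanish on part of $\M$ and need not have constant rank. This case thus extends the theorem of \cite{MMV} to Proca fields whose mass is generated by an arbitrary Higgs background, including vortices and monopoles.
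\end{remark}

\subsection{The Fierz--Pauli field}
Let $n\geq3$ and $\Ric=\Lambda g$. The \textbf{Fierz--Pauli operator} with parameter $m^2\in\RR$ is the formally selfadjoint operator on $S^2T^*\M$ with quadratic form
\begin{equation}\label{eq:FP}
(h|\P_Eh)+m^2\int_\M\big(h_{\mu\nu}h^{\mu\nu}-(\tr h)^2\big)\vol_g .
\end{equation}
Its classical theory on Einstein spacetimes is discussed in \cite{Be}. The proof below uses a vector and a scalar Stueckelberg field, as in \cite{Zi}.

\begin{theorem}\label{thm:FP}
Let $m^2\notin\{0,\frac{n-2}{n-1}\Lambda\}$. The Fierz--Pauli operator is Green hyperbolic. It has a Hadamard state if and only if $m^2>\max\{0,\frac{n-2}{n-1}\Lambda\}$, and then it has a pure quasifree one.
\end{theorem}
\begin{proof}
Put
\[
\alpha:=-\frac{\sqrt2\,m^2}{n-2},\qquad\beta:=2m^2\Big(\frac{n-1}{n-2}m^2-\Lambda\Big)\neq0 .
\]
Let $\V_0=T^*\M\oplus\RR$, with fiber metric $g^\sharp\oplus m^2$. Let $\V_1=S^2T^*\M\oplus T^*\M\oplus\RR$, with the direct sum of \eqref{eq:dewitt}, $m^2g^\sharp$ and $\beta$. Define
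\[
\K(X,\epsilon):=(\sd X+\alpha\epsilon g,\ X+d\epsilon,\ \epsilon),
\]
and let $\D_0,\D_1$ act as $\Delta_L-2\Lambda+m^2$ on every component. Then $\D_1\K=\K\D_0$, and (G3) holds.

From \eqref{eq:dewitt} we have $\langle\alpha g,h\rangle=2^{-1/2}m^2\tr h$ and $\langle\alpha g,\alpha g\rangle=-\frac n{n-2}m^4$. For a real test section $u=(X,\epsilon)$, the mixed terms in $(\K u|\K u)$ are
\[
2m^2\int_\M\big(\epsilon\dv X+g^\sharp(X,d\epsilon)\big)\vol_g=0 .
\]
Since $\beta-\frac n{n-2}m^4=m^2(m^2-2\Lambda)$, the remaining terms add up to $(u|\D_0u)$. Thus $\K^\dagger\K=\D_0$, and $\P:=\D_1-\K\K^\dagger$ satisfies (G1) and (G2).

The system is massive with $\V=S^2T^*\M$, because $(X,\epsilon)\mapsto(X+d\epsilon,\epsilon)$ has a differential inverse and $n(n+1)/2>n+1$. We have $\K^\dagger\I h=(\sd^\dagger h,2^{-1/2}\tr h)$, so
\[
(h|\P_uh)=(h|\P_Eh)+m^2(h|h)-\frac{m^2}2\int_\M(\tr h)^2\,\vol_g .
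\]
This is \eqref{eq:FP}.

It remains to compare $\ind\V_1$ with $\rk\V_0=n+1$. If $m^2<0$, then $\ind\V_1\geq2n-1>n+1$. If $m^2>0$, then $\ind\V_1$ equals $n+1$ for $\beta>0$ and $n+2$ for $\beta<0$. The theorem now follows from Proposition~\ref{prop:massive}.
\end{proof}

\section{Conclusion and future outlook}\label{sec:concl}
For gauge systems in the sense of Definition~\ref{def:gauge}, the existence of Hadamard states is decided in a single fiber. Neither the topology nor the infrared behavior of the background is an obstruction.

Our construction gives no control of the state at infinity, and it does not preserve the symmetries of the background. In particular, it does not answer the question on ground states raised in \cite{MMV}. We have also proved purity only for massive systems. In general, purification changes the two-point function on $\cZ\times\cZ$, and one would have to show that the change extends to a smooth kernel.

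\begin{question}
Does every gauge system with $\ind\V_1=\rk\V_0$ have a pure quasifree Hadamard state?
\end{question}

Condition (G3) excludes reducible gauge symmetries, such as those of $p$-form fields with $p\geq2$. The proof of Proposition~\ref{prop:correct} uses only the seminorm of Proposition~\ref{prop:p}, so it would apply to them once such a seminorm is found.

\begin{question}
Does Theorem~\ref{thm:1} extend to reducible gauge theories, with $\rk\V_0$ replaced by the rank of $\sk(\xi)$ at null covectors?
\end{question}

\end{document}
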